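# The complete divisibility conjecture of Russo and Zak, and normalized tangent bundles of Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the complete divisibility conjecture of Russo and Zak, which classifies the cases of equality in Segre's lower bound for the degree of a dual variety. We make no assumption on dimension, degree or singularities. We also disprove the related conjecture of Fu and Liu on Fano manifolds with pseudoeffective normalized tangent bundle, and show that it holds when the tangent bundle is stable.

## 1. Introduction

We work over $\mathbb C$, and $\mathbb P(V)$ denotes the space of lines in $V$.

### 1.1. Equality in Segre's inequality

Let $Z\subset\mathbb P^N$ be an irreducible variety of dimension $k$ whose dual variety is a hypersurface $\{F=0\}$, with $F$ irreducible of degree $d$. The number $d$ is the *codegree* of $Z$. Suppose that the Hessian determinant $h_F$ is not identically zero. B. Segre [Se] proved in 1951 that $F^{N-k-1}$ divides $h_F$. Hence
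$$d\ \ge\ \frac{2(N+1)}{k+2}. \tag{1}$$
Equality holds exactly when $h_F$ is a constant multiple of $F^{N-k-1}$. The *complete divisibility conjecture* of Russo and Zak ([Z2]; see [FL, §1]) predicts all the cases of equality. We prove it.

**Theorem A.** *Let $Z\subset \mathbb P^N$ be an irreducible variety, possibly singular, whose dual is a hypersurface $\{F=0\}$ with $h_F\not\equiv0$. Equality holds in (1) if and only if $Z$ is projectively equivalent to one of the following, where $d\ge2$.*

| $Z$ | $F$ | $N+1$ | $k$ | codegree |
|---|---|---|---|---|
| smooth quadric, $k\geq 1$ | quadratic form | $k+2$ | $k$ | $2$ |
| Veronese $v_2(\mathbb P^{d-1})$ | symmetric determinant | $d(d+1)/2$ | $d-1$ | $d$ |
| Segre $\mathbb P^{d-1}\times\mathbb P^{d-1}$ | determinant | $d^2$ | $2d-2$ | $d$ |
| $\mathrm{Gr}(2,2d)$ | Pfaffian | $d(2d-1)$ | $4d-4$ | $d$ |
| Cayley plane $E_6/P_1$ | Cartan cubic | $27$ | $16$ | $3$ |

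**Previous results.** The case $d=2$ is trivial. For smooth $Z$, the case $d=3$ follows from Zak's classification of smooth varieties of codegree three [Z1, Ch. IV]. Fu and Liu [FL] studied smooth varieties of small codegree in low dimension.

There are related characterizations under different hypotheses. Etingof–Kazhdan–Polishchuk [EKP] and Chaput–Sabatino [CS] treat cubics with polynomial multiplicative Legendre transform. Ye [Ye] treats Legendrian varieties of codegree four. To my knowledge the conjecture was open in general, even for smooth $Z$.

Landsberg, Manivel and Ressayre [LMR] considered forms of degree $d$ in $d^2$ variables whose dual variety has dimension at most $2d-2$. They showed that the orbit closure of the determinant is an irreducible component of this locus. Theorem A gives a global statement.

**Corollary.** *An irreducible form of degree $d$ in $d^2$ variables, with nonzero Hessian and with dual variety of dimension at most $2d-2$, is the $d\times d$ determinant in suitable linear coordinates.*

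### 1.2. Normalized tangent bundles

Let $X$ be a projective manifold of dimension $n$. Let $\pi:\mathbb P(T^*X)\to X$ be the projection and $\zeta$ the tautological class, so that $\pi_*\mathcal O(j\zeta)=S^jT_X$. The *normalized tangent bundle* of $X$ is called pseudoeffective, or big, if the class $\zeta+\frac1n\pi^*K_X$ is.

**Conjecture (Fu–Liu [FL]).** *A Fano manifold of Picard number one and dimension at least three has pseudoeffective normalized tangent bundle if and only if it is one of*
$$Q^n,\qquad \mathrm{LG}(d,2d),\qquad \mathrm{Gr}(d,2d),\qquad \mathrm{OG}^+(2d,4d),\qquad E_7/P_7. \tag{2}$$

Fu and Liu proved this for rational homogeneous spaces. Under hypotheses on the variety of minimal rational tangents (VMRT), they reduced it to the Russo–Zak conjecture. We show that it is false in general.

**Theorem B.** *For $m\ge3$, let $X_m$ be Pasquier's horospherical Fano manifold of type $(B_m,\omega_{m-1},\omega_m)$. It has Picard number one and dimension $m(m+3)/2$, and $-K_{X_m}=\mathcal O(m+2)$. We have*
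$$H^0\bigl(X_m,\,S^3T_{X_m}\otimes\mathcal O(-1)\bigr)\neq0 .$$
*For $m\ge6$ the normalized tangent bundle of $X_m$ is big, and $X_m$ is a counterexample to the Fu–Liu conjecture.*

The first of these counterexamples has dimension $27$ and index $8$. Their tangent bundles are unstable by a theorem of Kanemitsu [Ka]. Part (ii) below shows that no counterexample has stable tangent bundle.

**Theorem C.** *Let $X$ be a Fano manifold of Picard number one and dimension at least three, with pseudoeffective normalized tangent bundle. Then $X$ is in the list (2) in each of the following cases.*

*(i) The VMRT at a general point is irreducible, and its dual is a hypersurface with nonzero Hessian.*

*(ii) $T_X$ is stable.*

Part (i) makes the conditional result of Fu and Liu unconditional. Part (ii) is a short deduction from theorems of Hwang–Mok and Höring–Peternell. We do not decide the case of strictly semistable $T_X$.

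### 1.3. Method

The proof of Theorem A has a parallel in the work of Alekseevsky and Cortés [AC]. They classify homogeneous special pseudo-Kähler manifolds by showing that an associated Lagrangian cone closes up to an orbit of highest weight vectors. They then realize the ambient module as the piece $\mathfrak l_{-1}$ of a graded simple Lie algebra.

In their setting a transitive group is given, whereas here it must be constructed. We obtain it from the Lagrangian graph of $d\log F$. Like the Lagrangian cones of special geometry, this graph carries two dual systems of affine coordinates. Equality in (1) forces the translations in the two systems to generate a graded simple Lie algebra, and $Z$ is then a highest weight orbit. Our grading has three terms, while theirs has five. For $d=3$ we obtain $\mathfrak{sp}_6,\mathfrak{sl}_6,\mathfrak{so}_{12},\mathfrak e_7$, the complexified symmetry algebras of the cases F, E6, E7, E8 in [AC].

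The use of Lie algebras of quadratic vector fields goes back to Kantor and Koecher; see [Koe]. A real positive definite analogue of Theorem 3 below is Casalis's classification of exponential families with homogeneous quadratic variance [Ca].

## 2. Equality makes the inverse Hessian quadratic

Let $W$ be the vector space, of dimension $r=N+1$, on which $F$ is a polynomial. Thus $Z\subset\mathbb P(W^*)$. Write $H(\xi):W\to W^*$ for the Hessian of $F$ at $\xi$. Euler's identity gives
$$H(\xi)\xi=(d-1)\,dF_\xi. \tag{3}$$
The first lemma is classical and does not require $h_F\not\equiv 0$.

**Lemma 1.** *If $d\geq 2$, then $H(\xi)$ has rank $k+2$ at a general point $\xi$ of the cone $C=\{F=0\}$.*

*Proof.* By biduality, $\xi\mapsto dF_\xi$ maps $C$ dominantly to the affine cone over $Z$. So at a general point, $H(\xi)$ maps the hyperplane $T_\xi C=\ker dF_\xi$ onto a space of dimension $k+1$.

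By (3), $\langle H(\xi)u,\xi\rangle=(d-1)\,dF_\xi(u)$. Hence $H(\xi)u$ annihilates $\xi$ if and only if $u\in T_\xi C$. A vector outside $T_\xi C$ therefore adds one dimension to the image. ∎

**Lemma 2.** *Suppose $h_F\not\equiv0$. Then (1) holds. In the case of equality, the entries of $F\cdot H^{-1}$ are homogeneous quadratic polynomials.*

*Proof.* Localize $\mathbb C[W]$ at the prime ideal $(F)$. Over this discrete valuation ring, $H$ has Smith normal form $\mathrm{diag}(F^{a_1},\dots,F^{a_r})$. By Lemma 1, exactly $c=r-k-2$ of the exponents are positive. Thus
$$r(d-2)=\deg h_F\ \ge\ d\sum_i a_i\ \ge\ dc,$$
which is (1).

If equality holds, every $a_i$ is $0$ or $1$, and $h_F$ is a constant multiple of $F^c$. The first fact says that $FH^{-1}$ has no pole along $\{F=0\}$. The second says that it has no other pole. Its entries are therefore polynomials, homogeneous of degree $d-(d-2)=2$. ∎

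## 3. From the Lagrangian graph to a graded Lie algebra

Call a polynomial a *basic norm* if, in suitable coordinates, it is one of the forms $F$ in Theorem A or the coordinate function on $\mathbb C$. These are the generic norms of the simple complex Jordan algebras. In the next theorem $F$ need not be irreducible or reduced.

**Theorem 3.** *Let $F$ be a form of degree $d\ge2$ on $W$ with $h_F\not\equiv0$. Suppose that $FH^{-1}$ has polynomial entries. Then there is a decomposition $W=W_1\oplus\dots\oplus W_s$ such that, up to a constant,*
$$F(\xi)=N_1(\xi_1)^{m_1}\cdots N_s(\xi_s)^{m_s},$$
*where $N_i$ is a basic norm on $W_i$ and $m_i\ge1$.*

*Proof.* **Step 1: two affine coordinate systems.** On $W^\circ=\{F\ne0\}$ define
$$p(\xi)=\frac{dF_\xi}{F(\xi)}\in W^*,\qquad g(\xi)=-Dp(\xi)=-\frac{H}{F}+p\otimes p\ :\ W\to W^*.$$
The graph of $p$ is a Lagrangian submanifold of $W\oplus W^*$; equivalently, $g$ is symmetric. Define
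$$P(\xi)=-FH^{-1}+\frac{\xi\otimes\xi}{d-1}\ :\ W^*\to W .$$
This matrix is symmetric, and by hypothesis its entries are quadratic forms in $\xi$.

We have $\langle p,\xi\rangle=d$ and, by (3), $H\xi=(d-1)Fp$. So for $a\in W^*$,
$$gPa=a+\Bigl(-1-\frac1{d-1}+\frac d{d-1}\Bigr)\langle a,\xi\rangle\,p=a .$$
Thus $P=g^{-1}$ on $W^\circ$. In particular $p$ is a second system of local coordinates there. Since $p$ is homogeneous of degree $-1$, we have $g\xi=p$, that is,
$$P(\xi)\,p(\xi)=\xi. \tag{4}$$
Differentiate (4) in a constant direction $u\in W$. Since $P\,\partial_up=-Pgu=-u$, we obtain
$$(\partial_uP)\,p=2u. \tag{5}$$

**Step 2: the Lie algebra.** Regard polynomial maps $v:W\to W$ as vector fields, with bracket $[v,v']=Dv'\cdot v-Dv\cdot v'$. Define:

- $\mathfrak l_{-1}=W$, the constant fields;
- $\mathfrak l_0$, the linear fields $\xi\mapsto A\xi$ for which $\langle p(\xi),A\xi\rangle$ is a constant $\chi(A)$;
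- $\mathfrak l_1$, the quadratic fields $q_a(\xi)=P(\xi)a$, for $a\in W^*$.

The condition defining $\mathfrak l_0$ says that $A$, acting as a derivation, satisfies $A\cdot F=\chi(A)F$. So $\mathfrak l_0$ is a Lie algebra, and it contains the Euler field $E(\xi)=\xi$.

We claim that $\mathfrak l=\mathfrak l_{-1}\oplus\mathfrak l_0\oplus\mathfrak l_1$ is a Lie algebra. Clearly $[\mathfrak l_{-1},\mathfrak l_{-1}]=0$ and $[\mathfrak l_0,\mathfrak l_{-1}]\subset\mathfrak l_{-1}$. There are three other brackets to check.

First, $Dp\cdot q_a=-gPa=-a$. So $q_a$ is the constant field $-a$ in the coordinates $p$. Hence $[\mathfrak l_1,\mathfrak l_1]=0$.

Second, let $A\in\mathfrak l_0$. Differentiating $\langle p,A\xi\rangle=\chi(A)$ gives $gA\xi=A^tp$, that is, $Dp\cdot A\xi=-A^tp$. So $A$ is also a linear field in the coordinates $p$. Computing in these coordinates gives $[A,q_a]=q_{A^ta}\in\mathfrak l_1$.

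Third, $[u,q_a]=(\partial_uP)a$ is a linear field. By (5) and the symmetry of $P$,
$$\langle p,(\partial_uP)a\rangle=\langle a,(\partial_uP)p\rangle=2\langle a,u\rangle .$$
Therefore
$$[u,q_a]\in\mathfrak l_0,\qquad \chi([u,q_a])=2\langle a,u\rangle. \tag{6}$$
This proves the claim. The operator $\operatorname{ad}E$ acts on $\mathfrak l_j$ as multiplication by $j$.

**Step 3: $\mathfrak l$ is semisimple.** Bracketing with a constant field is differentiation. Hence every nonzero ideal of $\mathfrak l$ contains a nonzero constant field.

Suppose that $\mathfrak a$ is a nonzero abelian ideal. Choose $0\neq u\in\mathfrak a\cap\mathfrak l_{-1}$ and $a\in W^*$ with $\langle a,u\rangle=1$. Put $A=[u,q_a]\in\mathfrak a$. Since $\mathfrak a$ is an abelian ideal, $(\operatorname{ad}A)^2=0$. Restricting to $\mathfrak l_{-1}$ gives $A^2=0$ in $\operatorname{End}W$. So $A$ acts nilpotently on the forms of degree $d$. But (6) gives $A\cdot F=2F$, a contradiction.

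**Step 4: reduction to simple factors.** Write $\mathfrak l=\bigoplus_i\mathfrak l^{(i)}$ as a sum of simple ideals. Each is stable under $\operatorname{ad}E$, hence graded. So $W=\bigoplus_i W_i$, where $W_i=\mathfrak l^{(i)}_{-1}\ne0$.

A quadratic field $v\in\mathfrak l^{(i)}_1$ commutes with $W_j$ for $j\ne i$, so it depends only on the component $\xi_i$. It takes values in $W_i$, because $2v(u)=[u,[u,v]]\in W_i$ for all $u\in W$. Decomposing $q_a$ into such fields, we see that the $W_i$-component of $P(\xi)a$ depends only on $\xi_i$.

Since $P$ is symmetric, its $(i,j)$ block depends only on $\xi_i$ and also only on $\xi_j$. For $i\ne j$ this block is therefore constant. Being homogeneous of degree two, it is zero.

Thus $g=P^{-1}$ is block diagonal. In other words, the mixed second derivatives of $\log F$ between different summands vanish. It follows that $F=\prod_iF_i(\xi_i)$ for polynomials $F_i$. Each $F_i$ is nonconstant because $g$ is invertible. The algebra $\mathfrak l^{(i)}_0$ preserves $W_i$ and kills the other summands, so $F_i$ is a semi-invariant of $\mathfrak l^{(i)}_0$.

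**Step 5: identification.** The nontrivial three-term gradings of simple complex Lie algebras are classical [KN]. They correspond to the irreducible compact Hermitian symmetric spaces. In each case the connected group with Lie algebra $\mathfrak l^{(i)}_0$ has an open orbit in $W_i$, as follows.

| $\mathfrak l^{(i)}$ | group and module $W_i$ | complement of the open orbit |
|---|---|---|
| $\mathfrak{sl}_{a+b}$ | $GL_a\times GL_b$ on $a\times b$ matrices | $\{\det=0\}$ if $a=b$; otherwise codimension $\ge2$ |
| $\mathfrak{sp}_{2a}$ | $GL_a$ on symmetric matrices | $\{\det=0\}$ |
| $\mathfrak{so}_{2a}$ | $GL_a$ on skew matrices | $\{\mathrm{Pf}=0\}$ if $a$ is even; otherwise codimension $3$ |
| $\mathfrak{so}_{a+2}$, $a\geq3$ | $\mathbb C^*\times SO_a$ on $\mathbb C^a$ | the quadric cone |
| $\mathfrak e_6$ | $\mathbb C^*\times \mathrm{Spin}_{10}$ on $\mathbb C^{16}$ | codimension $5$ |
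| $\mathfrak e_7$ | $\mathbb C^*\times E_6$ on $\mathbb C^{27}$ | the Cartan cubic |

The hypersurface $\{F_i=0\}$ is invariant, so it lies in the complement of the open orbit. This excludes the cases of codimension at least two. In every remaining case the complement is the irreducible hypersurface defined by a basic norm $N_i$. Hence $F_i$ is a constant multiple of a power of $N_i$. ∎

**Proof of Theorem A.** Suppose equality holds in (1). By Lemma 2, Theorem 3 applies. Since $F$ is irreducible of degree at least two, it is one of the five forms in the statement. By biduality, $Z$ is the dual of $\{F=0\}$. This is the highest weight orbit listed in the same row.

Conversely, these five forms are classically known to have nonzero Hessian, and $d(k+2)=2(N+1)$ in each row. ∎

**Proof of the Corollary.** With $N+1=d^2$, inequality (1) reads $k\ge2d-2$. So equality holds. The only form in Theorem A of degree $d$ in $d^2$ variables is the determinant. ∎

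**Remark.** The Hessian hypothesis cannot be dropped. Let $F=u^tMu$, where $u\in\mathbb C^3$ and $M$ is a symmetric $3\times3$ matrix. This is an irreducible cubic in nine variables, and its partial derivatives are linearly independent. Its Hessian has a $6\times6$ zero block, and the off-diagonal block has rank three when $u\ne0$. So the Hessian has rank six there, and $k=4$ by Lemma 1. Thus $d(k+2)=18=2(N+1)$, but $h_F\equiv0$ and $F$ is not in the list.

## 4. The counterexamples: proof of Theorem B

### 4.1. The variety

Fix $m\ge3$ and a nondegenerate quadratic form on $U=\mathbb C^{2m+1}$. Let $\Delta$ be the spin module. Consider the isotropic Grassmannians
$$Y=\mathrm{OG}(m-1,U)\subset\mathbb P(\Lambda^{m-1}U),\qquad \Sigma=\mathrm{OG}(m,U)\subset\mathbb P(\Delta),$$
with tautological subbundles $S$ and $S'$. Then $\det S=\mathcal O_Y(-1)$ and $\det S'=\mathcal O_\Sigma(-2)$. Moreover,
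$$\dim Y=\tfrac12(m-1)(m+4),\qquad -K_Y=\mathcal O_Y(m+1),\qquad \dim\Sigma=\tfrac12m(m+1).$$

Let $\Omega\subset Y\times\Sigma$ be the variety of flags $S\subset S'$. The variety
$$X=X_m\subset\mathbb P(\Lambda^{m-1}U\oplus\Delta)$$
is the union of the lines joining $y$ to $z$, for $(y,z)\in\Omega$. Equivalently, it is the closure of the $\mathrm{Spin}(U)$-orbit of the sum of the two highest weight vectors. Pasquier [Pa] proved that $X$ is smooth, has Picard number one, and is not homogeneous. These are the only results about $X$ that we quote.

A fibre of $\Omega\to Y$ is the conic of isotropic lines in $S^\perp/S$. The bundle $\det S'^*$ has degree two on this conic, so its image in $\mathbb P(\Delta)$ is a line $\mathbb P(R_y)$. This defines a homogeneous subbundle $R\subset\Delta\otimes\mathcal O_Y$ of rank two.

At the base point, the weights of $R$ are $(\frac12,\dots,\frac12,\pm\frac12)$. Their sum is the highest weight of $\Lambda^{m-1}U$. Hence $\det R=\mathcal O_Y(-1)$, and $R(1)\cong R^*$.

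Projection from $\mathbb P(\Delta)$ now identifies
$$X^\circ:=X\setminus\Sigma\ \cong\ \operatorname{Tot}R(1)\ \cong\ \operatorname{Tot}R^*.$$
Under this identification, $\mathcal O_X(1)$ is the pullback of $\mathcal O_Y(1)$. Thus $\dim X=m(m+3)/2$, and $\Sigma$ has codimension $m$ in $X$. On $X^\circ$ the anticanonical bundle is the pullback of $K_Y^{-1}\otimes\det R^*$. Therefore $-K_X=\mathcal O_X(m+2)$.

### 4.2. A twisted vector field on $\operatorname{Tot}R$

The fibres of $\Omega\to\Sigma$ parametrize the hyperplanes of $S'$. So
$$T_{\Omega/\Sigma}=S^*\otimes(S'/S)=S^*\otimes\mathcal O_Y(1)\otimes\mathcal O_\Sigma(-2).$$
A nonzero linear form on $U$ gives a nonzero section of $S^*$, and hence a nonzero section
$$\theta_0\in H^0\bigl(\Omega,\ T_{\Omega/\Sigma}\otimes\mathcal O_Y(-1)\otimes\mathcal O_\Sigma(2)\bigr).$$

Let $\widehat\Sigma\subset\Delta\setminus\{0\}$ be the punctured cone over $\Sigma$. The complement of the zero section in $\operatorname{Tot}R$ is $\Omega\times_\Sigma\widehat\Sigma$. At a point $(y,\eta)$ of this space, evaluate the factor $\mathcal O_\Sigma(2)$ of $\theta_0$ on $\eta^{\otimes2}$. We obtain a nonzero vector field $\theta$ with values in $\mathcal O_Y(-1)$. It is tangent to the fibres over $\widehat\Sigma$ and has weight two under dilations of $\eta$.

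Choose local coordinates $y_i$ on $Y$, linear fibre coordinates $\eta_1,\eta_2$ on $R$, and a local frame of $\mathcal O_Y(-1)$. Then
$$\theta=\sum_i a_i(y,\eta)\,\partial_{y_i}+\sum_j b_j(y,\eta)\,\partial_{\eta_j},$$
where $a_i$ is homogeneous of degree two in $\eta$ and $b_j$ is homogeneous of degree three. These coefficients are holomorphic for $\eta\in\mathbb C^2\setminus\{0\}$. By Hartogs' theorem they are polynomials in $\eta$. So $\theta$ extends to all of $\operatorname{Tot}R$.

### 4.3. Exchanging positions and momenta

We use the canonical isomorphism $\Phi:T^*\operatorname{Tot}R^*\to T^*\operatorname{Tot}R$ over $Y$ (see [KS, §5.5]). Let $w_1,w_2$ be the fibre coordinates on $R^*$ dual to $\eta_1,\eta_2$. Then $\Phi$ sends
$$\sum \xi_i\,dy_i+\sum\eta_j\,dw_j\ \text{ at }(y,w)\qquad\text{to}\qquad \sum\xi_i\,dy_i-\sum w_j\,d\eta_j\ \text{ at }(y,\eta).$$

This does not depend on the coordinates. Indeed, $\eta\in R_y$ is the restriction of the first covector to the fibre $R_y^*$. The second covector is then determined by the condition that the pullbacks of the two covectors to $\operatorname{Tot}(R\oplus R^*)$ differ by $d\langle\eta,w\rangle$.

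View $\theta$ as an $\mathcal O_Y(-1)$-valued function on $T^*\operatorname{Tot}R$, and pull it back by $\Phi$. We get a nonzero $\mathcal O(-1)$-valued function on $T^*X^\circ$, given locally by
$$\sigma=\sum_i a_i(y,\eta)\,\xi_i-\sum_j b_j(y,\eta)\,w_j .$$
It is a homogeneous cubic in the cotangent coordinates $(\xi,\eta)$. So it is a section of $S^3T_X\otimes\mathcal O_X(-1)$ over $X^\circ$. Since $\Sigma$ has codimension at least two, it extends to $X$. This proves the nonvanishing in Theorem B.

### 4.4. Bigness

Put $L=\pi^*\mathcal O_X(1)$. We have shown that $\zeta-\frac13L$ is $\mathbb Q$-effective. With $n=\dim X$, the normalized class is
$$\zeta+\tfrac1n\pi^*K_X=\zeta-\mu L,\qquad \mu=\frac{2(m+2)}{m(m+3)}.$$
The inequality $\mu<\frac13$ is equivalent to $m^2-3m-12>0$, which holds for $m\ge6$.

For $t\gg0$ the class $\zeta+tL$ is ample. When $m\geq6$, the class $\zeta-\mu L$ is a convex combination, with positive coefficients, of this ample class and the effective class $\zeta-\frac13L$. It is therefore big. Since $X$ is not homogeneous, it is not in the list (2). ∎

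## 5. Proof of Theorem C

Let $n=\dim X$.

**Part (i).** Let $\mathcal C_x\subset\mathbb P(T_xX)$ be the VMRT at a general point. Fu and Liu [FL] prove that if the normalized tangent bundle is pseudoeffective and the dual of $\mathcal C_x$ is a hypersurface, then
$$\operatorname{codeg}\mathcal C_x\le\frac{2n}{\dim\mathcal C_x+2}.$$
So equality holds in (1), and $\mathcal C_x$ is in the list of Theorem A. Those five families are, in order, the VMRTs of the five families in (2).

Mok's recognition theorem [Mo] states that a Fano manifold of Picard number one, whose general VMRT is projectively equivalent to that of an irreducible compact Hermitian symmetric space of rank at least two, is isomorphic to that space. This proves (i).

**Part (ii).** We use two results.

**(HM)** (Hwang–Mok [HM].) A uniruled projective manifold with a holomorphic $G$-structure, where $G\subsetneq GL_n(\mathbb C)$ is connected, reductive and irreducible, is an irreducible compact Hermitian symmetric space.

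**(HP)** (Höring–Peternell [HP, Theorem 1.1].) Let $\mathcal E$ be a vector bundle on a projective $n$-dimensional manifold with ample class $A$. Suppose that $c_1(\mathcal E)=0$, that every $S^j\mathcal E$ is $A$-stable, and that the tautological class of $\mathcal E$ is pseudoeffective. Then $c_2(\mathcal E)\cdot A^{n-2}=0$.

We also use standard facts about Hermite–Einstein metrics, for which see [Kob].

By Uhlenbeck–Yau [UY], the stable bundle $T=T_X$ has a Hermite–Einstein metric. The holonomy group $K$ of its Chern connection at a point $x$ is connected, since $X$ is simply connected. It acts irreducibly on $T_x$, since $T$ is stable. Each $S^jT$ is a parallel orthogonal direct sum of stable holomorphic subbundles.

*Case 1: some $S^jT$ is not stable.* Then $S^jT$ has a holomorphic, parallel, orthogonal projection $e\ne0,1$. Let $G$ be the identity component of the stabilizer of $e_x$ in $GL(T_x)$. This algebraic group is closed under adjoints, so it is reductive. It contains $K$, so it is irreducible. It is a proper subgroup, because $S^jT_x$ is irreducible under $GL(T_x)$.

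As $e$ is holomorphic and parallel, the frames in which $e$ has the same expression as at $x$ form a holomorphic reduction of the frame bundle. Since $X$ is simply connected, a connected component of this reduction is a $G$-structure. By (HM), $X$ is Hermitian symmetric. By the homogeneous case of the conjecture [FL], it is in the list (2).

*Case 2: every $S^jT$ is stable.* We derive a contradiction. Choose $t\equiv1\pmod n$ such that $A=-tK_X$ is very ample. Embed $X$ by $A$ and choose general homogeneous coordinates. Let $f:X'\to X$ be the preimage of $X$ under the map that raises each coordinate to the $n$-th power. This is the Bloch–Gieseker covering.

By Bertini's theorem, $X'$ is smooth. Also $f_*\mathcal O_{X'}$ is the direct sum of $\mathcal O_X$ and negative powers of $A$; in particular $X'$ is connected. The bundle $f^*A$ is an $n$-th power. Since $t\equiv1\pmod n$, we get $f^*K_X=M^{\otimes n}$ for a line bundle $M$. Then $\mathcal E=f^*T\otimes M$ has $c_1=0$ and pseudoeffective tautological class.

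Each $f^*S^jT$ is polystable with respect to $f^*A$ [HL, Lemma 3.2.3]. The stability of $S^jT$ and the description of $f_*\mathcal O_{X'}$ give
$$\operatorname{End}(f^*S^jT)=\operatorname{Hom}(S^jT,\ S^jT\otimes f_*\mathcal O_{X'})=\mathbb C .$$
So every $S^j\mathcal E$ is stable. By (HP), $c_2(\mathcal E)\cdot(f^*A)^{n-2}=0$. Equivalently,
$$\bigl(2n\,c_2(T)-(n-1)\,c_1(T)^2\bigr)\cdot A^{n-2}=0.$$

This is the equality case of the Kobayashi–Lübke inequality, so the Hermite–Einstein connection on $T$ is projectively flat. Its connected holonomy group $K$ then consists of scalars. This contradicts the irreducibility of $K$. ∎

## References

[AC] D. V. Alekseevsky, V. Cortés, *Classification of stationary compact homogeneous special pseudo-Kähler manifolds of semisimple groups*, Proc. London Math. Soc. 81 (2000).

[Ca] M. Casalis, *Les familles exponentielles à variance quadratique homogène sont des lois de Wishart sur un cône symétrique*, C. R. Acad. Sci. Paris 312 (1991).

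[CS] P.-E. Chaput, P. Sabatino, *On homaloidal polynomial functions of degree 3 and prehomogeneous vector spaces*, Collect. Math. 64 (2013).

[EKP] P. Etingof, D. Kazhdan, A. Polishchuk, *When is the Fourier transform of an elementary function elementary?*, Selecta Math. 8 (2002).

[FL] B. Fu, J. Liu, *Normalized tangent bundle, varieties with small codegree and pseudoeffective threshold*, J. Inst. Math. Jussieu 23 (2024); arXiv:2206.03770.

[HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.

[HM] J.-M. Hwang, N. Mok, *Uniruled projective manifolds with irreducible reductive G-structures*, J. reine angew. Math. 490 (1997).

[HP] A. Höring, T. Peternell, *Algebraic integrability of foliations with numerically trivial canonical bundle*, Invent. Math. 216 (2019).

[Ka] A. Kanemitsu, *Fano manifolds and stability of tangent bundles*, J. reine angew. Math. 774 (2021).

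[KN] S. Kobayashi, T. Nagano, *On filtered Lie algebras and geometric structures I*, J. Math. Mech. 13 (1964).

[Kob] S. Kobayashi, *Differential Geometry of Complex Vector Bundles*, Princeton, 1987.

[Koe] M. Koecher, *Imbedding of Jordan algebras into Lie algebras I*, Amer. J. Math. 89 (1967).

[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[LMR] J. M. Landsberg, L. Manivel, N. Ressayre, *Hypersurfaces with degenerate duals and the Geometric Complexity Theory Program*, Comment. Math. Helv. 88 (2013).

[Mo] N. Mok, *Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents*, AMS/IP Stud. Adv. Math. 42 (2008).

[Pa] B. Pasquier, *On some smooth projective two-orbit varieties with Picard number 1*, Math. Ann. 344 (2009).

[Se] B. Segre, *Bertini forms and Hessian matrices*, J. London Math. Soc. 26 (1951).

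[UY] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian-Yang-Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).

[Ye] Y.-G. Ye, *Legendrian varieties of codegree four, the curvature quartic and Freudenthal triple systems*, arXiv:2612.13558.

[Z1] F. L. Zak, *Tangents and Secants of Algebraic Varieties*, AMS, 1993.

[Z2] F. L. Zak, *Determinants of projective varieties and their degrees*, in *Algebraic Transformation Groups and Algebraic Varieties*, Encyclopaedia Math. Sci. 132, Springer, 2004.
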